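\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage{enumerate}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\UU}{\mathrm{U}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\bs}{\backslash}
\newcommand{\eps}{\varepsilon}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\den}{\operatorname{den}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

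\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\title{A sup-norm saving linear in the rank for cusp forms of $\PGL(n,\ZZ[i])$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that on compact subsets of $\PGL_n(\ZZ[i])\bs\PGL_n(\CC)/\PU_n$, every $L^2$-normalized Hecke--Maa{\ss} cusp form of Laplace eigenvalue $\lambda$ is $O(\lambda^{n(n-1)/4-(n-1)/80+\eps})$. The saving in the exponent, previously an unspecified positive number depending on $n$, thus grows linearly with the rank. The bound is unconditional, and it follows from an estimate in terms of the spectral density which is uniform up to the walls of the Weyl chambers.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be an $L^2$-normalized joint eigenfunction of the invariant differential operators on a locally symmetric space $X$, with Laplace eigenvalue $\lambda_F$. On a compact set $\Omega\subset X$, local harmonic analysis gives Sarnak's bound \cite{Sarnak}
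\begin{equation}\label{eq:baseline}
\|F|_\Omega\|_\infty\ll_\Omega\lambda_F^{\frac{\dim(X)-\rk(X)}{4}}.
\end{equation}
For Hecke eigenfunctions on arithmetic quotients, the sup-norm problem is to lower this exponent. The size of the saving measures how far such eigenfunctions are from concentrating at a point.

Strong savings are known in small rank, starting with the work of Iwaniec and Sarnak \cite{IS}. In arbitrary rank, the results are mostly qualitative. Blomer and Maga \cite{BM} obtained a power saving for $\PGL_n(\ZZ)$, recently extended to non-spherical forms in \cite{BHMM}. Gillman \cite{Gillman} made the saving of \cite{BM} explicit, and it decays faster than exponentially in $n$. This paper is about the space
\[
X:=\Gamma\bs G/K,\qquad \Gamma:=\PGL_n(\ZZ[i]),\qquad G:=\PGL_n(\CC),\qquad K:=\PU_n,
\]
for which the exponent in \eqref{eq:baseline} is $n(n-1)/4$. Here an unspecified saving follows from a general theorem of Marshall \cite{Marshall}, and Maga and Z\'abr\'adi \cite{MZ} gave a different, effective proof.

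We need some notation. A Hecke--Maa{\ss} cusp form $\phi$ on $X$ has a spectral parameter $\mu_\phi\in\CC^n$ with coordinate sum zero, normalized to be real in the tempered case. Its imaginary part is bounded. We put $\mu_\phi^*:=\Re\mu_\phi$ and
\[
D(\nu):=\prod_{1\leq j<l\leq n}(1+|\nu_j-\nu_l|)^2,\qquad\text{so that}\qquad D(\mu_\phi^*)\ll\lambda_\phi^{\frac{n(n-1)}{2}}.
\]
The local bound is $D(\mu_\phi^*)^{1/2}$, and \cite[Theorem~1]{MZ} improves it to $D(\mu_\phi^*)^{1/2-\delta}$ for some $\delta=\delta(n)>0$. We prove that any $\delta<1/(40n)$ is admissible.

\begin{theorem}\label{thm:main}
Let $n\geq2$ and $\eps>0$, and let $\Omega\subset X$ be compact. Every $L^2$-normalized Hecke--Maa{\ss} cusp form $\phi$ on $X$ satisfies
\[
\|\phi|_\Omega\|_\infty\ll_{n,\Omega,\eps}D(\mu_\phi^*)^{\frac12-\frac1{40n}+\eps},
\]
and consequently
\[
\|\phi|_\Omega\|_\infty\ll_{n,\Omega,\eps}\lambda_\phi^{\frac{n(n-1)}4-\frac{n-1}{80}+\eps}.
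\]
\end{theorem}

For $n=2$, Blomer, Harcos and Mili\'cevi\'c \cite{BHM} proved the stronger bound $D(\mu_\phi^*)^{5/12+\eps}$, so we assume $n\geq3$ from now on.

The period formula of Lapid and Offen \cite{LO} suggests that the optimal value of $\delta$ is $1/4$. We do not reach this, nor any $\delta$ independent of $n$. The order $1/n$ is, however, the natural limit of amplification with absolute values on the geometric side. Heuristically, an amplifier with $H$ terms bounds $|\phi|^2$ at best by $D/H+H^{n-1}D^{1/2}$, where $D=D(\mu_\phi^*)$, and this corresponds to $\delta=1/(4n)$. We make no claim that the constant $40$ is optimal.

The earlier arguments replace all the approximate equations satisfied by the Hecke matrices by exact ones, which is possible only for very short amplifiers. We work instead with the lattice $\Lambda\cap\gamma^{-1}\Lambda$ attached to a matrix $\gamma$. It typically has a basis of length only the $2n$th root of its index. In Section~\ref{sec:balls}, a non-divergence estimate in the style of Eskin, Margulis and Mozes \cite{EMM} gives a count which is just on the border of being useful, with a gain if this lattice is skew. In Section~\ref{sec:balanced}, we gain in the remaining case by counting $\gamma$ one basis vector at a time. The obstruction there is a rational Hermitian form preserved by $\gamma$, as in \cite{BM}. We remove it by never using a prime together with its conjugate, as in \cite{MZ}, and by omitting a few primes depending on the point, as in \cite{Marshall}. Finally, the usual amplifier supported on the first $n$ powers of primes would lose a factor $n$ in the exponent, so we construct a different one in Section~\ref{sec:reduction}.

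\section{Reduction to a weighted counting problem}\label{sec:reduction}

Fix a small $\omega>0$, and write
\[
\cO:=\ZZ[i],\qquad D:=D(\mu_\phi^*),\qquad \tau:=D^{\frac1{n(n-1)}},\qquad Z:=\tau^{\frac1{20+\omega}}.
\]
We may assume that $D$ is large. Implied constants may depend on $n,\Omega,\omega$ and on $\eps$, an arbitrarily small positive number which can change from line to line. We write $N$ for the norm of an ideal of $\cO$, and $\|\cdot\|$ for the operator norm of a matrix.

We use the standard test function (see \cite[Section~3.1]{Marshall}). It is a smooth bi-$K$-invariant function $f$ on $G$, supported in a compact set depending only on $n$. Its spherical transform $\tilde f$ is nonnegative on the spectrum, and satisfies $\tilde f(\mu_\phi)\geq1$ and
\begin{equation}\label{eq:localization}
\tilde f(\nu)\ll_A\max_{\mu}(1+|\nu-\mu|)^{-A}\qquad\text{for real $\nu$ and all $A>0$},
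\end{equation}
where $\mu$ runs through the permutations of $\mu_\phi^*$. The pre-trace formula is
\begin{equation}\label{eq:pretrace}
\int\tilde f(\mu_\varpi)\overline{F_\varpi(x)}F_\varpi(y)\,d\varpi=\sum_{\gamma\in\Gamma}f(x^{-1}\gamma y),
\end{equation}
where the Hecke eigenfunctions $F_\varpi$ run through the whole spectrum of $L^2(X)$.

Represent a given point of $\Omega$ by a matrix $g$ in a fixed compact subset of $\SL_n(\CC)$, and put
\[
\Lambda:=g^{-1}\cO^n,\qquad\cG:=g^{-1}\GL_n(\QQ(i))g.
\]
For $\gamma\in\cG$, let $\den(\gamma)$ be the index ideal of $\Lambda$ in $\Lambda+\gamma\Lambda$. A prime divides it exactly if $g\gamma g^{-1}$ is not integral at that prime. Fix a compact subset of $\GL_n(\CC)$, on which the implied constants may also depend. For $R\in\{1,2,4,\dotsc\}$, let $\cG(R)$ consist of those $\gamma\in\cG$ in this compact set for which
\[
R^{2n}\leq N(\den(\gamma))<(2R)^{2n}.
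\]
Given a set $\cE$ of primes, we call $\gamma$ \emph{$\cE$-admissible} if $\det\gamma\in\cO^\times$, and $\den(\gamma)$ is coprime to its own conjugate and to every prime in $\cE$.

\begin{proposition}\label{prop:main}
If $R^9\leq\tau$, then
\begin{equation}\label{eq:count-all}
\sum_{\gamma\in\cG(R)}|f(\gamma)|\ll D^{1+\eps}R^{2n^2+2}.
\end{equation}
Moreover, there is a set $\cE$ of $O(D^\eps)$ primes, depending on $g$ and $D$, such that for $R\leq Z^2$,
\begin{equation}\label{eq:count-admissible}
\sum_{\substack{\gamma\in\cG(R)\\ \gamma\text{ is $\cE$-admissible}}}|f(\gamma)|\ll D^{1+\eps}R^{2n^2}\min(R,Z)^{1-n}.
\end{equation}
\end{proposition}

We now deduce Theorem~\ref{thm:main}. For a nonzero ideal $m$, let $\mathcal{M}_m$ be the set of matrices in $\cO^{n\times n}$ whose determinant generates $m$, and let $T_mF(x):=\sum_{B\in\GL_n(\cO)\bs\mathcal{M}_m}F(Bx)$. Write the eigenvalue of $T_m$ on $F_\varpi$ as $N(m)^{(n-1)/2}\lambda_\varpi(m)$, and its degree as $N(m)^{n-1}d(m)$. Both $\lambda_\varpi$ and $d$ are multiplicative, $d(m)\ll N(m)^\eps$, and $1\leq d(\pi)\leq2$ for primes $\pi$. We usually drop the subscript $\varpi$. The measure $d\sigma:=\tilde f(\mu_\varpi)|F_\varpi(g)|^2d\varpi$ is nonnegative, and gives $\phi$ mass at least $|\phi(g)|^2$. By \eqref{eq:pretrace},
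\begin{equation}\label{eq:hecke}
N(mm')^{\frac{n-1}2}\int\overline{\lambda(m)}\lambda(m')\,d\sigma=\frac14\sum_{B\in\GL_n(\cO)\bs\mathcal{M}_m}\ \sum_{B'\in\mathcal{M}_{m'}}f(g^{-1}B^{-1}B'g).
\end{equation}
For a given $\gamma=g^{-1}B^{-1}B'g$, the possible cosets of $B$ correspond to the lattices $g^{-1}B^{-1}\cO^n$ which contain $\Lambda+\gamma\Lambda$ with index ideal $m/\den(\gamma)$.

This has two consequences. First, a lattice has $O(t^n)$ superlattices of index at most $t$. If $m,m'$ run through ideals of norm $\asymp H$ not exceeding $\tau^{2n/9}$, then \eqref{eq:count-all} gives
\begin{equation}\label{eq:first-amplifier}
|\phi(g)|^2\Bigl(\sum_m|\lambda_\phi(m)|\Bigr)^2\leq\sum_{m,m'}\Bigl|\int\overline{\lambda(m)}\lambda(m')\,d\sigma\Bigr|
\ll H\sum_{\gamma}\frac{|f(\gamma)|}{N(\den(\gamma))^n}\ll D^{1+\eps}H^{1+\frac1n}.
\end{equation}
Here $\gamma$ runs through the matrices occurring in \eqref{eq:hecke}. Secondly, define the real multiplicative function $\rho=\rho_\varpi$ by
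\begin{equation}\label{eq:rho}
|\lambda(m)|^2=\sum_{a\mid m}d(m/a)\rho(a).
\end{equation}
Taking $m'=m$ in \eqref{eq:hecke} and inverting the convolution, we get
\begin{equation}\label{eq:rho-geometric}
\int\rho(a)\,d\sigma=\frac1{4N(a)^{n-1}}\sum_{\det\gamma\in\cO^\times,\ \den(\gamma)=a}f(\gamma).
\end{equation}

Fix a large integer $k$, on which implied constants may depend, and define $L$ by $(2L)^{2k+n}=Z^{4n}$. Then $L^k\leq Z^{2n}\ll L^{k+n}$. We claim that
\begin{equation}\label{eq:goal}
|\phi(g)|^2\ll D^{1+\eps}L^{2n+1}Z^{1-n}.
\end{equation}
Since $Z^{n-1}=D^{1/((20+\omega)n)}$, Theorem~\ref{thm:main} follows on taking $k$ large and $\omega$ small.

Choose one prime above each split rational prime in $[L,2L)$, and discard those in $\cE$. There remain $\gg L/\log L$ primes. If $|\lambda_\phi(\pi)|^2\geq1/2$ for at least half of them, we apply \eqref{eq:first-amplifier} to the products of $k$ distinct such primes. This gives $|\phi(g)|^2\ll D^{1+\eps}L^{-k(n-1)/n}$, which is stronger than \eqref{eq:goal}.

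Otherwise, let $\cP$ consist of those of our primes with $|\lambda_\phi(\pi)|^2<1/2$. Then $\#\cP\gg L/\log L$, and $\rho_\phi(\pi)\leq-1/2$ on $\cP$. For real numbers $t_\pi$ and the elementary symmetric polynomial $e_{2k}$, Newton's identities give
\[
(2k)!\,e_{2k}(t)=\Bigl(\sum t_\pi\Bigr)^{2k}+O\Bigl(\sum_{j=2}^{2k}\Bigl|\sum t_\pi\Bigr|^{2k-j}\Bigl(\sum t_\pi^2\Bigr)^{j/2}\Bigr).
\]
By Young's inequality, $(\sum t_\pi)^{2k}\leq2(2k)!\,e_{2k}(t)+O((\sum t_\pi^2)^k)$. We take $t_\pi=\rho(\pi)$ and integrate, obtaining
\begin{equation}\label{eq:second-amplifier}
|\phi(g)|^2(\#\cP)^{2k}\ll\Sigma_{2k}+L^k\Sigma_0+\int\Bigl(\sum_{\pi\in\cP}|\lambda(\pi)|^4\Bigr)^kd\sigma,\qquad\Sigma_l:=\sum_a\Bigl|\int\rho(a)\,d\sigma\Bigr|,
\end{equation}
where $a$ runs through the products of $l$ primes of $\cP$, repetitions allowed. By \eqref{eq:rho-geometric} and \eqref{eq:count-admissible} with $R^{2n}\asymp L^l$,
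\begin{equation}\label{eq:Sigma}
\Sigma_l\ll D^{1+\eps}\max(R,Z)^{2n}Z^{1-n}\ll D^{1+\eps}L^{\max(l,k)+n}Z^{1-n},\qquad0\leq l\leq2k+n.
\end{equation}

It remains to treat the integral in \eqref{eq:second-amplifier}. We use the following bound, familiar from density theorems (cf.\ \cite{Blomer}):
\begin{equation}\label{eq:turan}
|\lambda(\pi)|^{2j}\ll_j\sum_{r=0}^{n-1}|\lambda(\pi^{j+r})|^2,\qquad j\geq1.
\end{equation}
To see it, recall that $\lambda(\pi^j)$ is the complete symmetric polynomial $h_j$ in the Satake parameters $\alpha_1,\dotsc,\alpha_n$. If $h_j,\dotsc,h_{j+n-1}$ vanish at some $\alpha\in\CC^n$, then $\prod(1-\alpha_lz)^{-1}$ is a polynomial, so $\alpha=0$. By homogeneity and compactness, $|h_{j+r}(\alpha)|\gg\max|\alpha_l|^{j+r}$ for some $r<n$. The Satake parameters have product $1$, so $\max|\alpha_l|\geq1$, and \eqref{eq:turan} follows.

If $t_{\pi_0}$ is the largest of some nonnegative numbers $t_\pi$, then $(\sum t_\pi)^k\ll t_{\pi_0}^k+e_k((t_\pi)_{\pi\neq\pi_0})$ and $\sum t_\pi^2\leq t_{\pi_0}\sum t_\pi$. With $t_\pi=|\lambda(\pi)|^2$ and \eqref{eq:turan}, this shows that
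\[
\Bigl(\sum_{\pi\in\cP}|\lambda(\pi)|^4\Bigr)^k\ll\sum_{\pi\in\cP}\sum_{r=0}^{n-1}\Bigl(|\lambda(\pi^{2k+r})|^2+\sum_m|\lambda(\pi^{k+r}m)|^2\Bigr),
\]
where $m$ runs through the products of $k$ distinct primes of $\cP\setminus\{\pi\}$. Expand the right-hand side by \eqref{eq:rho}. An ideal $a$ with $l$ prime factors occurs $O(L^{1+\min(k,2k+n-l)})$ times, since it prescribes at least $l-k-n$ prime factors of $m$. By \eqref{eq:Sigma}, each of the three terms in \eqref{eq:second-amplifier} is then $O(D^{1+\eps}L^{2k+2n+1}Z^{1-n})$. This proves \eqref{eq:goal}, and it remains to establish Proposition~\ref{prop:main}.

\section{Counting in small balls}\label{sec:balls}

By a lattice we mean a discrete $\cO$-submodule $\Delta$ of a Hermitian space. If it has rank $r$, we write $\ell_1(\Delta)\leq\dotsb\leq\ell_r(\Delta)$ for its successive minima over $\cO$, $\|\Delta\|$ for the length of the exterior product of a basis, and $\Delta^\#$ for its dual. Quotients by primitive sublattices are identified with orthogonal projections. We use freely the standard facts
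\[
\|\Delta\|\asymp\prod_j\ell_j(\Delta),\qquad\ell_j(\Delta^\#)\ell_{r+1-j}(\Delta)\asymp1,\qquad\#\{v\in\Delta:|v|\leq t\}\asymp\prod_j\Bigl(1+\frac t{\ell_j(\Delta)}\Bigr)^2,
\]
and $\|W\cap W'\|\,\|W+W'\|\leq\|W\|\,\|W'\|$ for sublattices $W,W'$. Also, dilating a symmetric convex body by a bounded factor changes its number of lattice points by a bounded factor. We measure the skewness of $\Delta$ by
\[
\Xi(\Delta):=\prod_{j<l}\frac{\ell_l(\Delta)}{\ell_j(\Delta)}.
\]
A basis $m_1,\dotsc,m_r$ is \emph{reduced} if $|m_j|\ll\ell_j(\Delta)$ for all $j$. Such bases exist, and the vectors $m_j/\ell_j(\Delta)$ are then orthonormal up to a bounded distortion. Multiplying one reduced basis by the upper unitriangular matrices over $\cO$ with $(j,l)$ entry at most $\ell_l(\Delta)/\ell_j(\Delta)$ in size, we obtain $\gg\Xi(\Delta)^2$ reduced bases.

For $Y\geq2$ and $S\in\CC^{n\times n}$, define the $2n\times2n$ matrices
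\[
a_Y:=\begin{pmatrix}Y^{-1/2}&0\\0&Y^{1/2}\end{pmatrix},\qquad u(S):=\begin{pmatrix}1&0\\S&1\end{pmatrix}.
\]
Let $\mathcal{H}(t)$ be the set of Hermitian $S$ with $\|S\|\leq t$. Let $\cF$ be a flag in $\CC^{2n}$ with dimensions $0=d_0<\dotsb<d_s=2n$, represented by unit vectors $v_j\in\bigwedge^{d_j}\CC^{2n}$. We put
\[
\xi_\cF(b):=\prod_{j=1}^{s-1}|bv_j|^{-(d_{j+1}-d_{j-1})},\qquad b\in\SL_{2n}(\CC).
\]
The proof of the first lemma is a uniform version of the comparison between real and complex log canonical thresholds (cf.\ \cite{Saito}).

\begin{lemma}\label{lemma:local}
Uniformly in $\cF$, we have $\int_{\mathcal{H}(2)}\xi_\cF(a_Yu(S))\,dS\ll Y^\eps$.
\end{lemma}
\begin{proof}
The Jacobian at $\cF$ of the action of $b$ on the flag manifold is $\xi_\cF(b)^2$. Hence $\int_{\UU_{2n}}\xi_\cF(a_Yk)^2dk=1$. For bounded complex $S$, write $u(S)=bk$ with $b$ block upper triangular and $k$ unitary. Then $a_Yba_Y^{-1}$ and its inverse are bounded, and $S\mapsto k$ is a chart of the Grassmannian $(\UU_n\times\UU_n)\bs\UU_{2n}$. Taking tensor products, we can write $\xi_\cF(a_Yu(S))=1/|p(S)|$, where $p$ is a vector-valued holomorphic polynomial of bounded degree. We conclude that
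\begin{equation}\label{eq:complex}
\int_{S\in\CC^{n\times n},\ \|S\|\ll1}|p(S)|^{-2}dS\ll1.
\end{equation}
Identify the Hermitian matrices with $\RR^d$ and $\CC^{n\times n}$ with $\CC^d$, where $d=n^2$. On bounded sets, $Y^{-O(1)}\leq|p|\leq Y^{O(1)}$. It is thus enough to show that $A_t:=\{S\in\mathcal{H}(2):|p(S)|\leq t\}$ has volume $O(Y^\eps t)$ for $t\geq Y^{-O(1)}$.

The Yomdin--Gromov lemma \cite{Gromov,Burguet} states that a semialgebraic subset of a fixed cube in $\RR^d$ is the union of the images of boundedly many $C^r$ maps on $(0,1)^d$ of bounded $C^r$ norm. The bounds depend only on the cube, on $r$, and on the number and degrees of the defining polynomials. We apply this to $A_t$, cut $(0,1)^d$ into cubes of side $\asymp Y^{-\eps}$, and rescale. Up to a null set, $A_t$ is then covered by the images of $O(Y^{d\eps})$ maps $\psi:(0,1)^d\to A_t$, each within $O(Y^{-r\eps})$ in $C^1$ of a polynomial map $\tilde\psi$ of degree less than $r$.

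If $r$ is large in terms of $\eps$, then $|p\circ\tilde\psi|\ll t$ on $(0,1)^d$. All norms on polynomials of bounded degree are equivalent. Hence $|p\circ\tilde\psi|\ll t$ and $\tilde\psi\ll1$ also on the unit polydisc $\mathbb{D}\subset\CC^d$, and the image of $\psi$ has volume
\[
\ll t+\int_{(0,1)^d}|\det\tilde\psi'|\ll t+\Bigl(\int_{\mathbb{D}}|\det\tilde\psi'|^2\Bigr)^{1/2}.
\]
By B\'ezout's theorem, almost every point of $\CC^d$ has $O(1)$ preimages under $\tilde\psi$. So the last integral is $\ll\operatorname{vol}(\tilde\psi(\mathbb{D}))$, which is $O(t^2)$ by \eqref{eq:complex}.
\end{proof}

We next combine the method of \cite{EMM} with the canonical polygon of a lattice \cite{Grayson}.

\begin{lemma}\label{lemma:nondivergence}
For every lattice $\Delta\subset\CC^{2n}$ of rank $2n$, we have $\int_{\mathcal{H}(1)}\Xi(a_Yu(S)\Delta)\,dS\ll Y^\eps\,\Xi(\Delta)$.
\end{lemma}
\begin{proof}
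We may assume $\|\Delta\|=1$. Let $Y_0\geq3$ be large in terms of $\eps$. Choose $C$ such that the matrices $b=a_{Y_0}u(S)$ with $S\in\mathcal{H}(2)$ change $\log\|W\|$ by at most $C/3$ for every lattice $W$. For primitive $W\subset\Delta$, put
\[
e(W):=\log\|W\|+C\rk(W)(2n-\rk(W)).
\]
Let $P_\Delta$ be the greatest convex function on $[0,2n]$ for which the \emph{excess} $e(W)-P_\Delta(\rk(W))$ is always nonnegative. The smallest $\|W\|$ in rank $j$ is $\asymp\ell_1(\Delta)\dotsm\ell_j(\Delta)$, so
\[
\widetilde\Xi(\Delta):=\exp\Bigl(-2\sum_{j=1}^{2n-1}P_\Delta(j)\Bigr)\asymp_C\Xi(\Delta).
\]
If neither of $W,W'$ contains the other, then $e(W\cap W')+e(W'')\leq e(W)+e(W')-2C$, where $W''$ is the saturation of $W+W'$. By convexity, the excesses of $W$ and $W'$ add up to at least $2C$. Hence the sublattices of excess less than $C$ form a chain.

The vertices of $P_{b\Delta}$ come from sublattices $bW$ such that $W$ has excess at most $2C/3$ in $\Delta$. These $W$ span a subflag $\cF$ of the chain. The polygon through the corresponding points $(\rk(W),e(W))$ lies above $P_\Delta$, so summing it over the integers gives $\widetilde\Xi(b\Delta)\leq\xi_\cF(b)\widetilde\Xi(\Delta)$. There are at most $4^n$ subflags. By Lemma~\ref{lemma:local} with $\eps/2$, the mean of $\widetilde\Xi(b\Delta)$ over $S\in\mathcal{H}(2)$ is at most $Y_0^\eps\widetilde\Xi(\Delta)$.

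We iterate this $j$ times, where $Y_0^j\asymp Y$, using
\[
a_{Y_0}u(S_j)\dotsm a_{Y_0}u(S_1)=a_{Y_0^j}u(S_1+Y_0^{-1}S_2+\dotsb+Y_0^{1-j}S_j).
\]
For fixed $S_2,\dotsc,S_j\in\mathcal{H}(2)$, the argument on the right covers $\mathcal{H}(1)$ as $S_1$ runs through $\mathcal{H}(2)$. The lemma follows.
\end{proof}

\begin{lemma}\label{lemma:sublattices}
Let $\Delta$ be a lattice of rank $2n$, and let $W$ be a primitive sublattice of rank $n$ with
$\kappa:=\prod_j\ell_j(W)^2/\prod_l\ell_l(\Delta)<1$.
The number of primitive sublattices $W'\subset\Delta$ of rank $n$ with $\ell_j(W')\asymp\ell_j(W)$ for all $j$ is
\[
\ll\Xi(\Delta)\kappa^n\Bigl(\frac1{\Xi(W)\Xi(\Delta/W)}+\kappa\Bigr).
\]
\end{lemma}
\begin{proof}
Counting reduced bases, we see that the number is
\[
\ll\Xi(W)^{-2}\prod_{j,l}\max\Bigl(1,\frac{\ell_j(W)}{\ell_l(\Delta)}\Bigr)^2=\Xi(W)^{-2}\kappa^n\exp\sum_{j,l}\Bigl|\log\frac{\ell_j(W)}{\ell_l(\Delta)}\Bigr|.
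\]
For $t\in\RR$, let $p$ and $q$ be the numbers of minima of $W$ and of $\Delta$ not exceeding $e^t$. Put $p':=q-p\geq0$ and $z:=q-2p$. The last sum is $\int(p(2n-q)+q(n-p))\,dt$, while
\[
\log\Xi(W)=\int p(n-p)\,dt,\qquad\log\Xi(\Delta)=\int q(2n-q)\,dt,\qquad\log\kappa=\int z\,dt.
\]
Our bound therefore equals $\Xi(\Delta)\kappa^n\exp\int I\,dt$, where
\[
I:=-p(n-p)-p'(n-p')=\tfrac12\bigl(z^2-q(2n-q)\bigr).
\]
If $p=q=n$ for some $t$, then $\ell_j(W)=\ell_j(\Delta)$ and $\ell_j(\Delta/W)\asymp\ell_{n+j}(\Delta)$ for $j\leq n$. In this case $\exp\int I\,dt\asymp1/(\Xi(W)\Xi(\Delta/W))$, as required.

Otherwise, let $c$ be the minimum of $I/z$ over the nonempty set where $z<0$. On this set, $0\leq p'<p\leq n$ and $(p,p')\neq(n,0)$, so $I/z=(p(n-p)+p'(n-p'))/(p-p')\geq1$. Thus $c\geq1$. It suffices to show that $I\leq cz$ everywhere, for then $\exp\int I\,dt\leq\kappa^c\leq\kappa$. This is clear where $z\leq0$. Let $t_1,t_2$ be points with $z_1>0>z_2$, subscripts denoting values at these points. The required inequality $I_1/z_1\leq I_2/z_2$ reads
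\[
z_1+|z_2|\leq\frac{q_1(2n-q_1)}{z_1}+\frac{q_2(2n-q_2)}{|z_2|}.
\]
As $z_1\leq q_1$ and $|z_2|\leq\min(q_2,2n-q_2)$, the right-hand side is at least $2n-q_1+\max(q_2,2n-q_2)$. If $t_1<t_2$, then $z_1\leq q_2$ and $|z_2|\leq2n-q_1$. If $t_1>t_2$, then $z_1+|z_2|=q_1-q_2-2(p_1-p_2)\leq2n-q_2$. In both cases we are done.
\end{proof}

For $\gamma\in\cG(R)$, we introduce the lattices
\[
\Lambda_\gamma:=\Lambda\cap\gamma^{-1}\Lambda,\qquad\Lambda^\gamma:=\Lambda+\gamma^{-1}\Lambda,\qquad\Lambda'_\gamma:=(\Lambda^\gamma)^\#=\Lambda^\#\cap\gamma^*\Lambda^\#.
\]
We have $\|\Lambda_\gamma\|^2=N(\den(\gamma))$ and $\|\Lambda_\gamma\|\|\Lambda^\gamma\|=|\det\gamma|^{-1}\asymp1$. Let $x_j$ and $y_j$ be $\ell_j(\Lambda_\gamma)$ and $\ell_j(\Lambda'_\gamma)$, rounded down to powers of $2$. Then
\[
x_1,y_1\gg1,\qquad x_1\dotsm x_n\asymp y_1\dotsm y_n\asymp R^n.
\]
A \emph{class} $\cC$ is the set of all $\gamma\in\cG(R)$ with given $x_j$ and $y_j$. There are $O(R^\eps)$ classes. We write $\Xi(x):=\prod_{j<l}x_l/x_j$, similarly $\Xi(y)$, and $\Xi(\cC):=\Xi(x)\Xi(y)$.

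\begin{lemma}\label{lemma:ball}
Let $\cC\subset\cG(R)$ be a class, let $b\in\GL_n(\CC)$ with $\|b^{\pm1}\|\ll1$, and let $0<\eta\leq R^{-2}$. Then
\[
\#\{\gamma\in\cC:\dist(\gamma,\UU_nb)\ll\eta\}\ll\eta^{-\eps}R^{2n^2}\bigl(\Xi(\cC)^{-1}+(\eta R^2)^n\bigr).
\]
\end{lemma}
\begin{proof}
We may assume that $\eta$ is small, since otherwise $\#\cC\ll1$. Covering $\UU_n$ by finitely many Cayley charts, we may also assume that $\gamma=k(1+iS_\gamma)(1-iS_\gamma)^{-1}b$, where $k\in\UU_n$ is fixed and $S_\gamma\in\CC^{n\times n}$ is within $O(\eta)$ of $\mathcal{H}(1/2)$. The map
\[
(v,v')\mapsto\Bigl(\frac{bv+k^{-1}v'}2,\frac{bv-k^{-1}v'}{2i}\Bigr)
\]
takes $\Lambda\oplus\Lambda$ to a lattice $\Delta$ with $\Xi(\Delta)\asymp\|\Delta\|\asymp1$, and the graph of $\gamma$ to the graph of $-S_\gamma$. The graph of $\gamma$ meets $\Lambda\oplus\Lambda$ in a copy of $\Lambda_\gamma$, and $(v,v')\mapsto v-\gamma^{-1}v'$ identifies the quotient with $\Lambda^\gamma$.

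Let $Y$ be a large constant times $\eta^{-1}$. If $\|S-S_\gamma\|\ll\eta$, then $a_Yu(S)=u(O(1))a_Yu(S_\gamma)$. Hence $\gamma$ yields a primitive sublattice of $a_Yu(S)\Delta$ with minima $\asymp Y^{-1/2}x_j$, whose quotient has minima $\asymp Y^{1/2}/y_{n+1-j}$. This sublattice determines $\gamma$, and Lemma~\ref{lemma:sublattices} applies with $\kappa\asymp(\eta R^2)^n$. Each $\gamma$ is obtained for a set of $S\in\mathcal{H}(1)$ of volume $\gg\eta^{n^2}$. We integrate over $S$ and apply Lemma~\ref{lemma:nondivergence}.
\end{proof}

\section{Counting in the balanced case}\label{sec:balanced}

Lemma~\ref{lemma:ball} saves nothing over $R^{2n^2}$ when $\Xi(\cC)$ is small, and the rational unitary matrices show that some arithmetic input is needed there. In this section, $Z$ is an arbitrary large parameter, and we assume that
\begin{equation}\label{eq:standing}
Z\leq R\leq Z^2,\qquad\eta=Z^{-18-\omega},\qquad\cC\subset\cG(R)\text{ is a class with }\Xi(\cC)\leq Z^{n-1}.
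\end{equation}
Let $\cC_\eta$ be the set of $\gamma\in\cC$ with $\|\gamma^*\gamma-1\|\leq3\eta$, and put
\[
\beta:=x_n/x_1,\qquad\beta':=y_n/y_1,\qquad h:=Z^3/x_1.
\]
Since $\Xi(x)\geq\beta^{n-1}$ and $\Xi(y)\geq\beta'^{\,n-1}$, we have
\begin{equation}\label{eq:shape}
\beta\beta'\leq Z,\qquad R/\beta\ll x_1\ll R\ll x_n\ll R\beta,\qquad R/\beta'\ll y_1\ll R\ll y_n\ll R\beta'.
\end{equation}

Let $\gamma\in\cC_\eta$, and let the columns of the matrix $M$ form a reduced basis of $\Lambda_\gamma$. For $E\in\ZZ^{n\times n}$, denote the columns of $ME$ by $w_1,\dotsc,w_n$. For $J\subset\{1,\dotsc,n\}$ and $r>0$, put
\[
U_J(r):=\{v\in\Lambda^\gamma:|v|\leq r,\ |\langle v,w_j\rangle|\leq\eta r|w_j|\text{ for all }j\in J\}.
\]
We call $E$ \emph{good} for $(\gamma,M)$ if the following conditions hold.
\begin{enumerate}[(a)]
\item All minors of $E$, of all sizes, are nonzero.
\item For each $j$, no nonzero $v\in\Lambda'_\gamma$ satisfies $|v|\leq R^2h$ and $\dist(v,\CC w_j)\leq\eta R^2h$.
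\item For each $J$ of size $n-1$, we have $U_J(h)=\{0\}$.
\end{enumerate}
The plan is as follows. If there is no bounded good $E$, then $\Lambda_\gamma$ and $\Lambda'_\gamma$ are nearly commensurable up to a scalar. This forces $\gamma$ to preserve a rational form, which contradicts admissibility. If $E$ is good, then the sets $U_J(r)$ are small, and these sets control the number of ways to extend $\gamma$ from a subspace.

\begin{lemma}\label{lemma:rigidity}
For each $\eps>0$, there is a finite set $\cN\subset\ZZ^n\setminus\{0\}$, depending only on $n$ and $\eps$, with the following property. Let $\Delta\subset\CC^n$ be a lattice of rank $n$ with $\ell_1(\Delta)\gg Z^{-1}$, and let $A\ll Z^4$, $\theta\leq Z^{-17}$. Suppose that for each $e\in\cN$, there is a nonzero $v_e\in\Delta$ with $|v_e|\ll A$ and $\dist(v_e,\CC e)\ll\theta A$. If $Z$ is large enough, then there are an invertible matrix $\Phi$ with columns in $\Delta$ and a scalar $t$ such that
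\[
\|\Phi-t\|\ll\theta AZ^\eps,\qquad|t|\ll AZ^\eps.
\]
\end{lemma}
\begin{proof}
Let $e_1,\dotsc,e_n$ be the standard basis. Starting from the points $e_j$ and $e_1+e_j$, every point of $\mathbb{P}^{n-1}(\QQ)$ can be reached by repeatedly intersecting two lines through points already constructed. Indeed, in each plane $\langle e_1,e_j,e_l\rangle$, this is the classical fact that a quadrangle generates the rational projective plane. A point with at least three nonzero coordinates lies on two lines, each joining a basis vector to a point of smaller support. Let $\cN$ represent the points needed to reach $f_z:=(1,z,\dotsc,z^{n-1})^t$ for $1\leq z\leq z_0$, where $z_0$ is large in terms of $n$ and $\eps$.

The angle between $v_e$ and $\CC e$ is $O(\theta AZ)=o(1)$, so linearly independent vectors $e$ have linearly independent $v_e$. If $e,e',e''$ are dependent, then $|v_e\wedge v_{e'}\wedge v_{e''}|\ll\theta A^3\ll Z^{-5}$. A nonzero exterior product of three lattice vectors has length $\gg Z^{-3}$, so this one vanishes. Hence there is an isomorphism $\Phi:\QQ(i)^n\to\QQ(i)\Delta$ with $\Phi e\in\CC v_e$ at the starting points. This relation is inherited by intersections of lines, so it holds on all of $\cN$.

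Scale $\Phi$ so that its matrix $\Phi_0$ with respect to a reduced basis of $\Delta$ is integral with coprime entries. The $v_e$ have coordinates $O(Z^5)$ in this basis, so $\det\Phi_0\ll Z^{C}$ by Cramer's rule, where $C$ depends only on $n$. Let $c_z$ be the greatest common divisor of the entries of $\Phi_0f_z$. It divides $\det\Phi_0$. A common divisor of any $n$ of the $c_z$ divides the corresponding Vandermonde determinant. Looking at each prime separately, we get $\prod_z|c_z|\ll|\det\Phi_0|^{n-1}$. For $z_0$ large, there are therefore $n+1$ values of $z$ with $c_z\ll Z^\eps$.

The lattice vector attached to $f_z$ is a nonzero integral multiple of $\Phi f_z/c_z$. So for these $z$, we have $|\Phi f_z|\ll AZ^\eps$ and $\Phi f_z=t_zf_z+O(\theta AZ^\eps)$ with scalars $t_z$. The linear relation among these $n+1$ vectors $f_z$ has no zero coefficient, and any $n$ of them are independent. Hence the $t_z$ agree up to $O(\theta AZ^\eps)$, and the lemma follows.
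\end{proof}

\begin{lemma}\label{lemma:good}
There are a constant $K_1$, depending only on $n$ and $\omega$, and a set $\cE(\cC)$ of $O(\log Z)$ primes with the following property. For every $\cE(\cC)$-admissible $\gamma\in\cC_\eta$ and every reduced basis $M$ of $\Lambda_\gamma$, some $E\in\{1,\dotsc,K_1\}^{n\times n}$ is good for $(\gamma,M)$.
\end{lemma}
\begin{proof}
Take $\cN$ from Lemma~\ref{lemma:rigidity} with $\eps=\omega/3$. For some $K_0\geq1$, a rational projective transformation maps $\cN$ into the affine grid $\{0,\dotsc,K_0\}^{n-1}$. By Gallai's theorem \cite[Section~2.3]{GRS}, if $K_1$ is large in terms of $n$, $K_0$ and the number of colours, then every colouring of $\{1,\dotsc,K_1\}^{n\times n}$ contains a monochromatic homothetic copy of $\{0,\dotsc,K_0\}^{n\times n}$.

Call $\gamma\in\cC_\eta$ \emph{exceptional} if, for some $M$, there is no good $E$ in this range. Colour each $E$ by the first of the conditions (a), (b), (c) which it violates, together with a minor, an index $j$ or a set $J$ responsible for this. Take a monochromatic grid. No minor vanishes on all of it, so (a) holds throughout, and there are two cases.

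In the first case, (b) fails for a fixed $j$. Let $e$ be the $j$th column of $E$. We have $|w_j|\asymp x_n$ by (a). So the vector $M^{-1}v$ of $\Delta:=M^{-1}\Lambda'_\gamma$ has length $O(A)$ and distance $O(\eta\beta A)$ from $\CC e$, where $A:=R^2h/x_n$.

In the second case, (c) fails for a fixed $J$, say $0\neq v\in U_J(h)$. Let $e$ be the vector of cofactors orthogonal to the columns of $E$ indexed by $J$. The vector $M^*v$ of $\Delta:=M^*\Lambda^\gamma$ is within $O(\eta hx_n)$ of $\CC e$. Its first coordinate is $O(hx_1)$, and that of $e$ is nonzero. So again it has length $O(A)$ and distance $O(\eta\beta A)$ from $\CC e$, now with $A:=hx_1=Z^3$.

In both cases, $\ell_1(\Delta)\gg Z^{-1}$ and $A\ll Z^4$ by \eqref{eq:shape}. Vary the first $n-1$ entries of the $j$th column in the first case, and the entries of the last row indexed by $J$ in the second. Then the last coordinate of $e$ is fixed and nonzero, and the others run through an invertible affine image of $\{0,\dotsc,K_0\}^{n-1}$. The directions $e$ thus include $T\cN$ for some $T$ in a fixed finite subset of $\GL_n(\QQ)$. We apply Lemma~\ref{lemma:rigidity} to $T^{-1}\Delta$ with $\theta=\eta\beta$, conjugate by $T$, and clear denominators. This gives an invertible $\Phi$ with columns in $\Delta$ such that $\|\Phi-t\|\ll\eta\beta AZ^\eps$ and $|t|\ll AZ^\eps$.

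In the first case, put $B:=M$ and $C:=M\Phi$. In the second, let $C$ be a reduced basis of $\Lambda'_\gamma$, and put $B:=M\Phi^*M^{-1}C$; here $\Phi^*M^{-1}C$ is integral by duality. Either way, $B$ and $C$ are invertible, with columns in $\Lambda_\gamma$ and $\Lambda'_\gamma$, respectively. In the two cases we have
\begin{align*}
&\|B\|\ll x_n,&&C=tB+O(\eta\beta Ax_nZ^\eps),\\
\text{respectively}\qquad&\|C\|\ll y_n,&&B=\bar tC+O(\eta\beta^2Ay_nZ^\eps).
\end{align*}
The pair $(\gamma B,(\gamma^*)^{-1}C)$ satisfies the same estimates, since $(\gamma^*)^{-1}=\gamma+O(\eta)$. In each of the two pairs, the first matrix has columns in $\Lambda$ and the second has columns in $\Lambda^\#$.

Let $(B_1,C_1)$ and $(B_2,C_2)$ be any two such pairs belonging to the same case, possibly for different exceptional matrices. Then $C_1^*B_2$ and $B_1^*C_2$ lie in $\cO^{n\times n}$, and they are close to multiples of a common matrix, namely $B_1^*B_2$ or $C_1^*C_2$. Viewed as vectors, they have an exterior product of size
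\[
\ll\eta\beta A^2x_n^4Z^{2\eps}=\eta\beta^3R^4Z^{6+2\eps},\qquad\text{respectively}\qquad\ll\eta\beta^2A^2y_n^4Z^{2\eps}\ll\eta\beta^2\beta'^{\,4}R^4Z^{6+2\eps}.
\]
Both are $O(Z^{-\omega/3})$, so the exterior product vanishes. Hence $C_2B_2^{-1}$ is proportional to $(C_1B_1^{-1})^*$. In each of the two cases, all the matrices $CB^{-1}$ are therefore proportional to one of them, say $Q=C_0B_0^{-1}$. Comparing the two pairs attached to $\gamma$, we find that
\begin{equation}\label{eq:exact}
\gamma=cQ^{-1}(\gamma^*)^{-1}Q\qquad\text{for some }c\in\QQ(i).
\end{equation}

Let $\cE(\cC)$ consist of the primes dividing the nonzero Gaussian integer $\det(B_0C_0)\ll Z^{O(1)}$ in either case. At any other prime, $Q$ maps the localization of $\Lambda$ onto that of $\Lambda^\#$. Suppose that an exceptional $\gamma$ is $\cE(\cC)$-admissible. Then $c^n=1$ in \eqref{eq:exact}. Since $R>1$, some prime $\pi$ divides $\den(\gamma)$, and then $\bar\pi$ does not. So $\gamma$ is an automorphism of $\Lambda$ locally at $\bar\pi$, and $(\gamma^*)^{-1}$ is an automorphism of $\Lambda^\#$ locally at $\pi$. By \eqref{eq:exact}, $\gamma$ preserves $\Lambda$ locally at $\pi$, a contradiction.
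\end{proof}

\begin{lemma}\label{lemma:boxes}
If $E\in\{1,\dotsc,K_1\}^{n\times n}$ is good for $(\gamma,M)$, then after a permutation of its columns,
\[
\prod_{j=1}^{n-1}\#U_{\{1,\dotsc,j\}}(x_{n-j})\ll R^{2n^2-2n}x_n^{2-2n}Z^{2-2n}\,\Xi(\cC).
\]
\end{lemma}
\begin{proof}
Let $x_1\leq r\leq x_n$, and put $\upsilon:=R^2/(y_1y_2)$. Then $1\ll\upsilon^n\asymp\prod_{j\leq2<l}y_l/y_j\leq\Xi(y)$.

First let $J=\{j\}$. Stretch $\Lambda^\gamma$ by $\eta^{-1}$ in the direction $w_j$, and let $\ell_1,\dotsc,\ell_n$ be the minima of the resulting lattice. Then $\#U_J(r)\ll\max_{0\leq l\leq n}r^{2l}/(\ell_1\dotsm\ell_l)^2$. We have $\ell_l\gg1/y_{n+1-l}$ and $\ell_1\dotsm\ell_n\asymp\eta^{-1}R^{-n}$. By (b), the dual lattice has first minimum at least $\eta R^2h$, so $\ell_1\dotsm\ell_{n-1}\gg R^{2-n}h$. Since $ry_1\gg1$ and $\eta rR^2h\ll1$, we get
\[
\#U_J(r)\ll r^{2n-4}(y_3\dotsm y_n)^2+r^{2n-2}R^{2n-4}h^{-2}+r^{2n}R^{2n}\eta^2\ll\frac{(Rr)^{2(n-1)}\upsilon^2}{(R\min(h,r))^2}.
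\]

Next let $\#J=n-1$. As in the previous proof, $M^*U_J(r)$ is within $O(\eta rx_n)$ of a complex line, so $U_J(r)$ is within $O(\eta\beta r)$ of a complex line. The exterior product of two of its elements is $O(\eta\beta x_n^2)=o(y_n^{-2})$, hence zero. Thus $U_J(r)$ lies in a lattice of rank one, and (c) gives
\[
\#U_J(r)\ll1+\frac{r^2}{h^2}\ll\frac{(Rr)^2}{(R\min(h,r))^2}.
\]

Addition maps $U_J(r)\times U_{J'}(r)$ into $U_{J\cap J'}(2r)$, and each fibre injects into $U_{J\cup J'}(2r)$. Therefore
\[
\#U_J(r)\,\#U_{J'}(r)\ll\#U_{J\cap J'}(r)\,\#U_{J\cup J'}(r).
\]
So if $G_j(r)$ is the geometric mean of $\#U_J(r)$ over the sets of size $j$, then $\log G_j(r)$ is convex in $j$ up to $O(1)$. Interpolating between $j=1$ and $j=n-1$, we obtain
\[
G_j(r)\ll\frac{(Rr)^{2(n-j)}\upsilon^{2(n-1-j)/(n-2)}}{(R\min(h,r))^2},\qquad1\leq j\leq n-1.
\]
Averaging over the permutations shows that, for one of them, the product in the lemma is at most
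\[
\prod_{j=1}^{n-1}G_j(x_{n-j})\ll\upsilon^{n-1}R^{2-2n}\prod_{l=1}^{n-1}\frac{(Rx_l)^{2l}}{\min(h,x_l)^2}.
\]
Here $\prod_{l<n}(Rx_l)^{2l}\asymp R^{2n^2}x_n^{-2n}\Xi(x)$. It remains to check that $\prod_{l<n}\min(h,x_l)\gg Z^{n-1}R/x_n$. If $x_1\geq Z$, this holds because $h\gg Z^3/R\geq Z$. If $x_1<Z$, then $x_n<Z^2<h$, and the product is $\asymp R^n/x_n$.
\end{proof}

\begin{lemma}\label{lemma:balanced}
Under \eqref{eq:standing}, the number of $\cE(\cC)$-admissible $\gamma\in\cC_\eta$ is $O(R^{2n^2+\eps}Z^{1-n})$.
\end{lemma}
\begin{proof}
For each such $\gamma$, take $\gg\Xi(x)^2$ reduced bases $M$ of $\Lambda_\gamma$ which differ by upper unitriangular matrices. For each $M$, choose $E$ by Lemma~\ref{lemma:good}, ordered as in Lemma~\ref{lemma:boxes}. Let $V_j$ be the span of $w_1,\dotsc,w_j$, and let $W_j\subset\CC^{2n}$ be the graph of $\gamma$ restricted to $V_j$. By (a), the flag spanned by the columns of $E$ is opposite to the standard flag, so no upper unitriangular matrix other than the identity fixes it. Hence $E$ and the flag $(W_1,\dotsc,W_n)$ determine $(\gamma,M)$. It is thus enough to show that the number of flags is
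\begin{equation}\label{eq:flags}
\ll\Xi(x)^2R^{2n^2+\eps}Z^{2-2n}\,\Xi(\cC).
\end{equation}
At the cost of a factor $R^\eps$, we consider only the triples $(\gamma,M,E)$ for which each $\#U_{\{1,\dotsc,j\}}(x_{n-j})$ has a given dyadic size $u_j$. Condition (a) implies that
\begin{equation}\label{eq:wedge}
|w_1\wedge\dotsb\wedge w_j|\asymp x_n\dotsm x_{n-j+1},\qquad\text{so}\qquad\dist(w_{j+1},V_j)\asymp x_{n-j}.
\end{equation}

The line $W_1$ is spanned by some $(w,w')\in\Lambda^2$ with $|w|,|w'|\ll x_n$ and $|w|^2-|w'|^2\ll\eta x_n^2\ll1$. We claim that there are $O(x_n^{4n-2+\eps})$ such pairs. Split the vectors into $O(x_n^{2n-2})$ cosets of the sublattice generated by a shortest vector of $\Lambda$. By Cauchy--Schwarz, it suffices to get the bound $O(x_n^{2+\eps})$ for pairs within one coset. These correspond to $z,z'\in\cO$ of size $O(x_n)$ with $|z-\alpha|^2-|z'-\alpha|^2\ll1$ for a fixed $\alpha\in\CC$. Given $d=z-z'\neq0$, the integer $\Re(\bar dz)$ takes $O(1)$ values, which leaves $O(1+x_n\gcd(\Re d,\Im d)/|d|)$ choices for $z$. Summing over $d$ and adding the diagonal proves the claim.

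Now fix $W_j$ with $1\leq j\leq n-1$, and fix one triple $(\gamma,M,E)$ leading to it. Any other triple leading to $W_j$ has a matrix $\gamma'$ which agrees with $\gamma$ on $V_j$. Its next subspace is $W_j+\CC(w,\gamma'w)$, where $w,\gamma'w\in\Lambda$ and $\dist(w,V_j)\ll x_{n-j}$. Consider
\[
v:=w-\gamma^{-1}\gamma'w\in\Lambda^\gamma.
\]
The matrix $\gamma^{-1}\gamma'$ fixes $V_j$ pointwise and is unitary up to $O(\eta)$. We may replace $w$ by its component orthogonal to $V_j$ in the formula for $v$, and we see that $v\in U_{\{1,\dotsc,j\}}(O(x_{n-j}))$. So there are $O(u_j)$ possibilities for $v$.

Two pairs $(w,\gamma'w)$ with the same $v$ differ by $(v_0,\gamma v_0)$, where $v_0\in\Lambda_\gamma$ and $\dist(v_0,V_j)\ll x_{n-j}$. Only the image of $v_0$ modulo $V_j$ affects $W_{j+1}$. By \eqref{eq:wedge}, the image $\Delta$ of $\Lambda_\gamma$ in $\CC^n/V_j$ has $\|\Delta\|\asymp x_1\dotsm x_{n-j}$. Its minima are $O(x_{n-j})$, because the first $n-j$ columns of $M$ are independent modulo $V_j$. Hence the number of possible $W_{j+1}$ is
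\[
\ll u_j\prod_{l\leq n-j}(x_{n-j}/x_l)^2.
\]
Altogether, the number of flags is $\ll x_n^{4n-2+\eps}\,\Xi(x)^2(R/x_n)^{2n}u_1\dotsm u_{n-1}$, and Lemma~\ref{lemma:boxes} gives \eqref{eq:flags}.
\end{proof}

\section{The endgame}

We need the decay of $f$ away from $K$, uniformly in $\mu_\phi$. General bounds for spherical functions on complex groups can be found in \cite{BMMP}. The following form has a short direct proof.

\begin{lemma}\label{lemma:kernel}
Let $S$ be a traceless Hermitian matrix with eigenvalues $s_1,\dotsc,s_n$. Then
\begin{equation}\label{eq:kernel-near}
f(e^S)\ll D(1+\tau\|S\|)^{-n/2}.
\end{equation}
If the indices are partitioned into at least two groups, the largest of size $m$, then
\begin{equation}\label{eq:kernel-far}
f(e^S)\ll D\tau^{-c_m}\prod_{j<l,\ j\not\sim l}|s_j-s_l|^{-1},\qquad c_m:=\max\Bigl(\frac n2,\frac{2(n^2-m^2)}9\Bigr),
\end{equation}
where $j\not\sim l$ means that $j$ and $l$ are in different groups.
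\end{lemma}
\begin{proof}
We may assume $\|S\|\ll1$. Let $V$ be the Vandermonde product. Up to a fixed rescaling of $\nu$, spherical inversion on a complex group \cite[Chapter~IV]{Helgason} gives
\[
f(e^S)\ll\int|\tilde f(\nu)\Psi(\nu,s)|V(\nu)^2d\nu,\qquad\Psi(\nu,s):=\frac{\det(e^{i\nu_js_l})}{V(\nu)V(s)},
\]
where $\nu$ is real with coordinate sum zero. By Harish-Chandra's formula, $\Psi$ is a constant multiple of $\int_{\UU_n}\exp(i\tr(\diag(\nu)k\diag(s)k^*))\,dk$. So it is entire, and it is bounded when $s$ is real and $s,\Im\nu$ are bounded. Put $\tau(\nu):=D(\nu)^{1/(n(n-1))}$. We claim that for real $\nu$ and bounded $s$,
\begin{equation}\label{eq:Psi}
\Psi(\nu,s)\ll\tau(\nu)^{-c_m}\prod_{j<l,\ j\not\sim l}|s_j-s_l|^{-1}.
\end{equation}
With \eqref{eq:localization}, this gives \eqref{eq:kernel-far}. It also gives \eqref{eq:kernel-near}: write $\Psi(\nu,s)=\Psi(t\nu,s/t)$ with $t=\|S\|$, split the eigenvalues at their largest gap, and use $\tau(t\nu)\gg1+t\tau(\nu)$.

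To prove \eqref{eq:Psi}, write $\Psi(\nu,s)$ as the mean of $\Psi(\nu',s)$, where $\nu'=\nu+z(1,\dotsc,n)$ and $z$ runs over a circle around $0$. We choose a bounded radius at distance at least $1$ from all the numbers $|\nu_j-\nu_l|/|j-l|$. Then $|\nu'_j-\nu'_l|\asymp1+|\nu_j-\nu_l|$. Take the Laplace expansion of the determinant along the groups, and bound each minor by its two Vandermonde products. This yields
\[
\Psi(\nu,s)\ll\prod_{j<l,\ j\not\sim l}|s_j-s_l|^{-1}\cdot\max\exp\Bigl(-\sum_{\text{separated }j<l}d_{jl}\Bigr),\qquad d_{jl}:=\log(1+|\nu_j-\nu_l|),
\]
where the maximum is over the partitions with the same group sizes.

The $d_{jl}$ satisfy the triangle inequality. Averaging it over the indices outside a group of size $m'$, we see that the sum of the $d_{jl}$ within the group is at most $(m'-1)/(n-m')$ times the sum over the pairs leaving it. Put $r:=n-m$. This ratio is $(m-1)/r$ for a largest group, and at most $(r-1)/r$ for every other group. Therefore
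\[
\binom n2\log\tau(\nu)=\sum_{j<l}d_{jl}\leq\frac{n-2+r}r\sum_{\text{separated }j<l}d_{jl}.
\]
Finally, $\binom n2\frac r{n-2+r}\geq c_m$, because $n-2+r\leq(n-1)r$, $n^2-m^2=r(2n-r)$, and
\[
4(n-2+r)(2n-r)\leq(3n-2)^2\leq9n(n-1).\qedhere
\]
\end{proof}

We now prove Proposition~\ref{prop:main}, with $Z=\tau^{1/(20+\omega)}$ as in Section~\ref{sec:reduction}. Assume $R^9\leq\tau$. For $\gamma\in\cG(R)$, let $S(\gamma)$ be the traceless part of $\frac12\log(\gamma^*\gamma)$, so that $f(\gamma)=f(e^{S(\gamma)})$. Divide $\cG(R)$ into $O(R^2)$ slices, in each of which $|\det\gamma|$ varies by at most $R^{-2}$, and consider one slice. By Lemma~\ref{lemma:ball}, summed over the classes, any ball of radius $R^{-2}$ contains $S(\gamma)$ for only $O(R^{2n^2+\eps})$ matrices $\gamma$ of the slice. Hence those with $\|S(\gamma)\|>5nR^{-2}$ contribute
\[
\ll R^{2n^2+\eps}R^{2(n^2-1)}\int_{4nR^{-2}<\|S\|\ll1}\ \sup_{\|S'-S\|\leq R^{-2}}|f(e^{S'})|\,dS
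\]
to $\sum|f(\gamma)|$, where $S$ and $S'$ are traceless and Hermitian.

Cut the ordered eigenvalues of $S$ into groups at the gaps exceeding $4R^{-2}$. There are at least two groups, and differences between groups change by bounded factors in passing to $S'$. In terms of the eigenvalues, $dS$ is a multiple of $V(s)^2ds$, which absorbs the product in \eqref{eq:kernel-far}. The largest group, of size $m$ say, has diameter $O(R^{-2})$, so it contributes a factor $O(R^{-2(m^2-1)})$ to the integral. The last display is therefore
\begin{equation}\label{eq:far}
\ll DR^{2n^2+\eps}\max_{m<n}R^{2(n^2-m^2)}\tau^{-c_m}\leq DR^{2n^2+\eps}\max_{m<n}(R^9/\tau)^{c_m}\leq DR^{2n^2+\eps}(R^9/\tau)^{n/2}.
\end{equation}
The slice has $O(R^{2n^2+\eps})$ remaining elements, each contributing $O(D)$. Summing over the slices proves \eqref{eq:count-all}.

We turn to \eqref{eq:count-admissible}, where $R\leq Z^2$. By \eqref{eq:count-all}, we may assume that $R$ is large. Only the slice with $|\det\gamma|=1$ occurs, and \eqref{eq:far} is $O(DR^{2n^2+\eps}Z^{-n})$. Put $\eta:=Z^{-18-\omega}$. Among the $O(R^{2n^2+\eps})$ remaining elements, those with $\|S(\gamma)\|>\eta$ satisfy $f(\gamma)\ll DZ^{-n}$ by \eqref{eq:kernel-near}, which is acceptable.

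For those with $\|S(\gamma)\|\leq\eta$, we use $f(\gamma)\ll D$ and count them class by class. Put $Z_1:=\min(R,Z)$. If $\Xi(\cC)>Z_1^{n-1}$, then Lemma~\ref{lemma:ball} bounds their number by $O(D^\eps R^{2n^2}Z_1^{1-n})$. Otherwise, since $Z_1\leq R\leq Z_1^2$ and $\eta\leq Z_1^{-18-\omega}$, Lemma~\ref{lemma:balanced} applies with $Z_1$ in place of $Z$. It gives the same bound for the $\cE(\cC)$-admissible ones. Let $\cE$ be the union of the sets $\cE(\cC)$ over all these classes and all $R\leq Z^2$. Then $\#\cE\ll D^\eps$, and \eqref{eq:count-admissible} holds.

This proves Proposition~\ref{prop:main}, and with it Theorem~\ref{thm:main}.

\end{document}
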